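\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\usepackage[margin=1in]{geometry}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\Cl{{\rm Cl}}
\def\Sel{{\rm Sel}}
\def\Disc{{\rm Disc}}
\def\cP{{\mathcal P}}
\def\cK{{\mathcal K}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sumf}{\sideset{}{^\flat}\sum}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{\noindent{\bf Proof:}}{$\Box$\vspace{2ex}}

\begin{document}

\title{On the distribution of 2-torsion in the class groups and narrow class groups of quartic fields, and on the signs of their units}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the joint limiting distribution of the 2-torsion subgroups of the class groups and narrow class groups of $S_4$-quartic fields, after removing the part given by genus theory. The fields may be subject to finitely many local conditions, and are ordered by the discriminants of their sextic resolvents. For fields of odd discriminant, the answer is exactly the law that Malle and Dummit--Voight conjectured for cubic fields, whose means $5/4$, $3/2$ and $2$ are the averages found by Bhargava and Varma. We also prove that in $100\%$ of these quartic fields every unit is a rational multiple of a square.

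For the usual ordering by discriminant, we prove the same laws in the limit over the positive-density families in which the discriminant is a large multiple of that of the cubic resolvent. In particular, a positive proportion of totally real $S_4$-quartic fields have totally positive fundamental units. All results are unconditional.
\end{abstract}

\section{Introduction}

For a number field $L$, write $\Cl_2(L)$ and $\Cl_2^+(L)$ for the 2-torsion subgroups of its class group and narrow class group. Bhargava and Varma~\cite{BV}, extending~\cite{B}, computed the mean sizes of these groups in every family of cubic fields cut out by finitely many local conditions. The means are $5/4$ and $2$ for totally real fields, and $3/2$ for complex fields. They asked for a heuristic that would account for the narrow class group.

These numbers are now understood as the means of conjectural probability laws. Put
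\[
\cP_u(r)=2^{-r(r+1)/2-ur}\prod_{i=1}^r(1-2^{-i})^{-1}\prod_{i>u}(1+2^{-i})^{-1}\qquad(r,u\ge0).
\]
Malle~\cite{Malle} predicts that a cubic field has $\dim\Cl_2=r$ with probability $\cP_2(r)$ if it is totally real, and $\cP_1(r)$ if it is complex. In the totally real case, Dummit and Voight~\cite{DV} predict that $\dim\Cl_2^+-\dim\Cl_2$ is independent of $r$, and equals $0$ or $1$ with probabilities $2/5$ and $3/5$. None of these probabilities is known for cubic fields.

The purpose of this article is to prove both laws for $S_4$-quartic fields. In even degree one must first remove the genus characters, as Gerth~\cite{Gerth} did for quadratic fields. Let $2^{g^+(L)}$ be the number of $d\in\Q^\times/\Q^{\times2}$ for which $L(\sqrt d)/L$ is unramified at all finite places, and let $2^{g(L)}$ be the number for which it is unramified at all places. Set
\[
\rho(L)=\dim\Cl_2(L)-g(L),\qquad \rho^+(L)=\dim\Cl_2^+(L)-g^+(L).
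\]

An $S_4$-quartic field $L$ has a cubic resolvent $K$, and $\Disc(L)=\Disc(K)f(L)^2$ for a positive integer $f(L)$. The action of $S_4$ on unordered pairs of embeddings defines the {\it sextic resolvent} $K_6$, a quadratic extension of $K$ of discriminant $\Disc(K)\Disc(L)$. We order the fields $L$ by
\[
H(L)=\Disc(K_6)^{1/2}=|\Disc(K)|\,f(L).
\]
If all inertia groups at odd primes have order at most 2, then the odd part of $H(L)$ is the product of the odd ramified primes. In this ordering no fixed field is the cubic resolvent of a positive proportion of the $L$; see~\cite{BL} for the role of such a condition in class group heuristics.

Fix a finite set $S$ of places containing $2$ and $\infty$, and a quartic \'etale algebra $L_v$ over $\Q_v$ for each $v\in S$. Let $\Sigma$ be the family of isomorphism classes of $S_4$-quartic fields with these completions. We attach to $\Sigma$ the integer $u=u_\infty+u_2$, where:
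\begin{itemize}
\item $u_\infty=1$ if $\Sigma$ is totally real, and $u_\infty=0$ otherwise;
\item $u_2=1$ if some factor of $L_2$ has odd ramification index; otherwise $2^{u_2}$ is the number of $d\in\{\pm1,\pm2\}$ for which $L_2(\sqrt d)/L_2$ is unramified.
\end{itemize}

\begin{theorem}\label{main}
Order the fields in $\Sigma$ by $H$, and let $r\ge0$.
\begin{itemize}
\item[{\rm(a)}] The density of fields with $\rho=r$ is $\cP_u(r)$.
\item[{\rm(b)}] If $\Sigma$ is not totally real, then $\rho^+=\rho$ for $100\%$ of the fields.
\item[{\rm(c)}] If $\Sigma$ is totally real, then $(\rho,\rho^+)=(r,r)$ and $(\rho,\rho^+)=(r,r+1)$ occur with the respective densities
\[
\frac{2^u-2}{2^u+1}\,\cP_u(r)\qquad\mbox{and}\qquad\frac3{2^u+1}\,\cP_u(r).
\]
\end{itemize}
\end{theorem}

Local conditions at odd primes thus have no effect on the distribution. For fields of odd discriminant we have $u=2$ in the totally real case and $u=1$ otherwise, and these are the laws of Malle and Dummit--Voight.

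Bhargava and Varma also showed that at least $75\%$ of totally real cubic fields have a unit of mixed signature. The conjectures of~\cite{DV} put the proportion with totally positive fundamental units at about $1.9\%$ in degree three, and about one in five million in degree five. Our quartic fields behave in the opposite way.

\begin{theorem}\label{units}
For $100\%$ of the fields $L\in\Sigma$, ordered by $H$, every unit of $L$ lies in $\Q^\times L^{\times2}$. In particular, $100\%$ of them have no unit of mixed signature.
\end{theorem}

Both theorems have counterparts for the ordering by discriminant.

\begin{theorem}\label{disc}
Let $\Sigma_N=\{L\in\Sigma:f(L)>N\}$, ordered by absolute discriminant. Then $\Sigma_N$ contains a positive proportion of all quartic fields. For each property in Theorems~$\ref{main}$ and~$\ref{units}$, the upper and lower densities of that property in $\Sigma_N$ both tend, as $N\to\infty$, to the density stated there.
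\end{theorem}

\begin{corollary}\label{c1}
Order the $S_4$-quartic fields of a given signature by absolute discriminant. For every $r\ge0$, a positive proportion of them have $\rho=\rho^+=r$. In the totally real case, a positive proportion also have $\rho=r$ and $\rho^+=r+1$.
\end{corollary}

\begin{corollary}\label{c2}
A positive proportion of totally real $S_4$-quartic fields, ordered by discriminant, have a system of totally positive fundamental units.
\end{corollary}

The theorem of Armitage and Fr\"ohlich (see~\cite{DV}) bounds $\dim\Cl_2^+-\dim\Cl_2$ by $2$ for quartic fields. We can say how often this bound is attained.

\begin{corollary}\label{c3}
Among totally real $S_4$-quartic fields of odd discriminant, ordered by $H$, the difference $\dim\Cl_2^+-\dim\Cl_2$ equals $1$ with density $2/5$ and equals $2$ with density $3/5$.
\end{corollary}

Earlier work on 2-torsion for $S_n$-fields with $n\ge3$ gives values of, or bounds for, first and second moments \cite{B,BV,HSV,BSS}, and existence results such as~\cite{BSSS}. We know of no earlier determination of a limiting distribution for such a family. Distributions modulo genus theory were obtained by Gerth~\cite{Gerth}, Fouvry--Kl\"uners~\cite{FK}, Smith~\cite{Smith} and Koymans--Pagano~\cite{KP}, for abelian extensions of a fixed field. In our setting the base field $K$ varies, and the distribution of its own class group is unknown.

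We should be clear about what is not proved. The conjectures for cubic fields remain open. We do not obtain the distribution in all of $\Sigma$ ordered by discriminant, since fields with $f(L)$ bounded then have positive density and retain the unknown distribution of $\Cl_2(K)$. We also make no claim about convergence of moments, or about elements of order~4.

The proof rests on the fact that all quartic fields with resolvent $K$ share one Galois module. We recall this parametrization, which goes back to Heilbronn~\cite{H}, in Section~2. In Section~3 we express $\rho$, $\rho^+$ and the units through Selmer groups of that module. In Section~4 we show that a certain random matrix produces an almost uniform Lagrangian subspace, as in the models of Poonen--Rains~\cite{PR} and~\cite{DV}. In Section~5 we show that the Selmer groups are governed by this matrix, an analogue of the R\'edei matrix used in~\cite{Gerth}, provided that $K$ satisfies a strong form of the Chebotarev theorem. In Section~6 we verify this proviso for almost all $K$, using a zero-density estimate in the manner of~\cite{PTW}, and prove the theorems. The corollaries are deduced in Section~7.

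\section{Parametrization of quartic fields with a given resolvent}

Let $K$ be a non-Galois cubic field and put $D=|\Disc(K)|$. Let $M=\F_2^2$, with $G_\Q$ permuting its three nonzero elements as it permutes the embeddings of $K$. A class $x\in H^1(\Q,M)$ defines an affine action $m\mapsto\sigma m+x(\sigma)$ on four points, and hence a quartic algebra $L_x$. This gives a bijection between the nonzero classes $x$ and the $S_4$-quartic fields with resolvent $K$.

The alternating form on $M$ identifies it with the even-weight summand of the permutation module $\F_2^3$. So $H^1(\Q,M)$ is the group of classes $\alpha\in K^\times/K^{\times2}$ of square norm. The sextic resolvent of $L_x$ is $K(\sqrt\alpha)$, and $f(L_x)^2$ is the norm of its relative discriminant over $K$; see~\cite{H,CT}.

Put $V_v=H^1(\Q_v,M)$ and $V_S=\bigoplus_{v\in S}V_v$. The local pairings $\la\ ,\ \ra$ with values in $\F_2$ are perfect. They are alternating, because $\la\alpha,\alpha\ra$ is the Hilbert symbol of $N\alpha$ and $-1$. The unramified subgroup $U_p\subset V_p$ has dimension $h_p=\dim H^0(\Q_p,M)$. It is Lagrangian for odd $p$, while $\dim V_2=2h_2+2$. The space $V_\infty$ has dimension 2 if $K$ is totally real, and is zero otherwise.

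For odd $p$, put $R_p=V_p/U_p$, which is dual to $U_p$, and put $a(p)=|R_p|-1$. Thus $a(p)=3$, $1$ or $0$ according as $K$ has three, two or one primes above $p$. Let $n(x)$ be the product of the primes $p\notin S$ with $x_p\notin U_p$. These are the primes outside $S$ above which all ramification indices of $L_x$ are even, and $n(x)$ is the part of $f(L_x)$ prime to $S$.

For a finite set $S'\supset S$, let $Y(S')$ be the group of classes unramified outside $S'$. Poitou--Tate duality~\cite[Ch.~VIII]{NSW} gives the following.
\begin{itemize}
\item[(PT)] An element $(w,(m_p))$ of $V_{S'}\oplus\bigoplus_{p\notin S'}R_p$ comes from $H^1(\Q,M)$ if and only if $\la y,w\ra+\sum_p\la y,m_p\ra=0$ for all $y\in Y(S')$. In particular, the image of $Y(S')$ in $V_{S'}$ is Lagrangian.
\end{itemize}

Write $Y=Y(S)$. Then $|Y|\ll_S|\Cl_2(K)|$. The mean value theorem of~\cite{B,BV} and the pointwise bound of~\cite{BSTTTZ} therefore give
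\begin{equation}\label{Y}
\sum_{K:\,D\le Z}|Y|\ll Z,\qquad |Y|\ll D^{0.28}.
\end{equation}

For $y\in H^1(\Q,M)$ and $p\notin S$, put $\lambda_y(p)=\sum_{0\ne m\in R_p}(-1)^{\la y,m\ra}$ if $y_p\in U_p$, and $\lambda_y(p)=0$ otherwise. In the first case $\lambda_y(p)+1$ is the number of factors $\Q_p$ in $L_y\otimes\Q_p$. Thus $\lambda_0=a$. For $y\ne0$ and $p\nmid\Disc(L_y)$, the number $\lambda_y(p)$ is the $p$th coefficient of $\zeta_{L_y}/\zeta$. Extend these functions multiplicatively, and put
\[
A_y(N)=\sumf_{n\le N}\lambda_y(n),
\]
where $\flat$ restricts the sum to squarefree integers prime to $S$.

\begin{lemma}\label{count}
Fix $s\in V_S$, and let $B(N)$ be the number of classes $x$ with $x_S=s$ and $n(x)\le N$. Then
\[
B(N)=|V_S|^{-1/2}\sum_{y\in Y}(-1)^{\la y,s\ra}A_y(N).
\]
At most $|Y|a(n)$ of these classes have $n(x)=n$. Hence $B(N)\ll|Y|N\log^2(2N)$.
\end{lemma}

\begin{proof}
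By (PT), the kernel of $Y\to V_S$ has order $|Y||V_S|^{-1/2}$. Each $(s,(m_p))$ that satisfies the condition in (PT) has this many preimages. Detect the condition by averaging over $y\in Y$, and sum over $(m_p)$. The last bound follows from $a(p)\le3$.
\end{proof}

This is an instance of the Poisson summation method of Alberts and O'Dorney~\cite{AO}.

Let $\cK$ be the set of pairs $(K,s)$ for which $s\in V_S$ defines the algebras $L_v$, $v\in S$. The fields $K$ that occur are those whose completions at $S$ are the resolvents of the $L_v$, and each occurs a bounded number of times. The family $\Sigma$ consists of the $L_x$ with $x\ne0$ and $(K,x_S)\in\cK$. For these fields $f(L_x)=f_S\,n(x)$, where $f_S$ depends only on $\Sigma$.

\section{Selmer groups, (narrow) class groups, and units}

Fix $L=L_x\in\Sigma$. Let $\Pi=\F_2^4$ be its permutation module, so that $H^1(\Q,\Pi)=H^1(L,\F_2)$, and let $\Pi_0$ be the even-weight submodule. We have exact sequences
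\[
0\to\Pi_0\to\Pi\to\F_2\to0,\qquad 0\to\F_2\to\Pi_0\to M\to0.
\]
The map $\Pi\to\F_2$ induces corestriction, and $\F_2\to\Pi$ induces restriction. The connecting map of the first sequence sends $1$ to a class $\tilde x\in H^1(\Q,\Pi_0)$ lifting $x$. The dot product on $\Pi_0$ descends to the alternating form on $M$.

For a prime $p$, let $E_p\subset H^1(\Q_p,\Pi_0)$ be the preimage of the group of unramified characters of $L\otimes\Q_p$. Let $\Lambda_p$ be the image of $E_p$ in $V_p$, and put $\Lambda_\infty=\F_2x_\infty$. Each $\Lambda_v$ depends only on $x_v$.

\begin{lemma}\label{local}
Each $\Lambda_v$ is isotropic and contains $x_v$. For odd $p$, the space $\Lambda_p$ is Lagrangian and equals $\F_2x_p+(U_p\cap x_p^\perp)$. Moreover,
\[
\dim(\Lambda_2\oplus\Lambda_\infty)=\tfrac12\dim(V_2\oplus V_\infty)-u.
\]
\end{lemma}

\begin{proof}
Unramified characters pair trivially, and $\tilde x$ has trivial image in $H^1(\Q,\Pi)$. This gives the first assertion.

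Put $k=\dim H^0(\Q_p,\Pi)$ and $k_0=\dim H^0(\Q_p,\Pi_0)$. Let $\iota=1$ if all ramification indices above $p$ are even, and $\iota=0$ otherwise. Corestriction restricts a character to $\Q_p^\times$, so the unramified characters with trivial corestriction form a space of dimension $k-1+\iota$. The kernel of $H^1(\Q_p,\Pi_0)\to H^1(\Q_p,\Pi)$ has dimension $1-k+k_0$. Hence $\dim E_p=k_0+\iota$.

Let $1+\gamma$ be the dimension of the space of characters in $H^1(\Q_p,\F_2)$ that become unramified over $L\otimes\Q_p$. This space is the preimage of $E_p$. The kernel of $H^1(\Q_p,\F_2)\to H^1(\Q_p,\Pi_0)$ has dimension $h_p-k_0+1$, so the kernel of $E_p\to V_p$ has dimension $\gamma+k_0-h_p$. Therefore
\[
\dim\Lambda_p=h_p+\iota-\gamma.
\]
For $p=2$ this is $\frac12\dim V_2-u_2$. For odd $p$ we have $\gamma=\iota$, so $\Lambda_p$ is Lagrangian.

On the inertia group, an element of $E_p$ dies in the cohomology of $\Pi$, and so equals $0$ or $\tilde x$. Thus $\Lambda_p\subset(\F_2x_p+U_p)\cap x_p^\perp$. For odd $p$ the dimensions agree, which gives the stated formula. Finally, $x_\infty\ne0$ exactly when $L$ is totally complex, and $V_\infty=0$ exactly when $L$ has two real places. So $\dim\Lambda_\infty=\frac12\dim V_\infty-u_\infty$.
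\end{proof}

Let $\Sel^+$ be the group of $y\in H^1(\Q,M)$ with $y_p\in\Lambda_p$ for all primes $p$. Let $\Sel$ be the subgroup on which also $y_\infty\in\Lambda_\infty$. Both groups contain $x$.

\begin{proposition}\label{selmer}
Suppose that $n(x)$ has a prime factor $q\equiv3\pmod 4$. Then $\rho(L)=\dim\Sel-1$ and $\rho^+(L)=\dim\Sel^+-1$. These are equal unless $L$ is totally real. If $L$ has a real place, then $g^+(L)=g(L)+1$.
\end{proposition}

\begin{proof}
Let $\psi\in H^1(L,\F_2)$ be unramified at all finite places. Its corestriction is then unramified at all finite places of $\Q$, and so is trivial. Hence $\psi$ lifts to $H^1(\Q,\Pi_0)$, uniquely up to $\tilde x$, and defines an element of $\Sel^+/\F_2x$. This element vanishes exactly when $\psi$ is restricted from $\Q$.

Conversely, let $y\in\Sel^+$. The obstruction to lifting $y$ to $H^1(\Q,\Pi_0)$ is a Brauer class that vanishes at all finite places, so a lift $\tilde y$ exists. Choose $\chi_p\in H^1(\Q_p,\F_2)$, almost all zero, with $\tilde y_p+\chi_p\in E_p$. There is a quadratic character $\chi$ of $\Q$ such that $\chi+\chi_p$ is unramified for every $p$. Then $\tilde y+\chi$ lies in every $E_p$. This proves the formula for $\rho^+$.

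If $L$ is totally complex, then $\rho=\rho^+$ by definition. Reciprocity gives $\la y_\infty,x_\infty\ra=0$ for $y\in\Sel^+$, so $\Sel=\Sel^+$.

Otherwise, $L(\sqrt{-q})$ gives a genus character that is nontrivial at every real place. Thus $g^+=g+1$, and the everywhere unramified $\psi$ have index 2 among those that take the same value at all real places. With two real places, every $\psi$ has the latter property because its corestriction is trivial, and $V_\infty=0$. With four real places, that property is equivalent to $y_\infty=0$. The formula for $\rho$ follows.
\end{proof}

The classes that come from units satisfy a further condition.

\begin{lemma}\label{unit}
Suppose that $n(x)$ has a prime factor $q\equiv3\pmod4$. To each unit $\eta$ of $L$ one can attach a class $y\in H^1(\Q,M)$ such that:
\begin{itemize}
\item[{\rm(a)}] $y_p\in\Lambda_p$ for all odd $p$;
\item[{\rm(b)}] $y$, as an element of $K^\times/K^{\times2}$, is a norm from $K_6$;
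\item[{\rm(c)}] if $y\in\F_2x$, then $\eta\in\Q^\times L^{\times2}$.
\end{itemize}
If $p\mid n(x)$ splits completely in $K$, then the local norms from $K_6$ form a proper subgroup of $\Lambda_p$.
\end{lemma}

\begin{proof}
The norm of $\eta$ is a square modulo $q$, so it equals 1. Choose square roots of the conjugates $\eta_1,\dots,\eta_4$ with product 1. The Galois group permutes these roots with an even number of sign changes. The signs form a cocycle with values in $\Pi_0$ that lifts the Kummer class of $\eta$. Let $y$ be its image in $H^1(\Q,M)$. Then (a) holds because $L(\sqrt\eta)/L$ is unramified at odd primes, and (c) follows from the two exact sequences.

Embed $K$ so that $G_K$ fixes the partition $\{1,2\},\{3,4\}$. The character of $G_K$ attached to $y$ is the product of the signs in positions 1 and 2. This is the character by which $G_K$ acts on $\nu=\sqrt{\eta_1}\sqrt{\eta_2}+\sqrt{\eta_3}\sqrt{\eta_4}$, and
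\[
\nu^2=\eta_1\eta_2+\eta_3\eta_4+2=N_{K_6/K}(1+\eta_1\eta_2).
\]
If $\nu$ were zero, then $\eta_i\eta_j=-1$ for all $i\ne j$, so $\eta$ would be rational with square $-1$. This proves~(b).

For the last assertion, write $K\otimes\Q_p=\Q_p^3$, with $x_p$ of odd valuation in the first two coordinates. If $v$ is a nonsquare unit, then $(v,v,1)$ lies in $U_p\cap x_p^\perp$ and is not a local norm.
\end{proof}

\section{Random Lagrangian subspaces}

In this section $V$ is a symplectic space of dimension $2d$ over $\F_2$. It has $N_d=\prod_{i=1}^d(2^i+1)$ Lagrangian subspaces. A given nonzero vector lies in a uniformly random one with probability $1/(2^d+1)$. The first lemma is standard; compare~\cite{PR,DV}.

\begin{lemma}\label{lag}
Let $\Lambda\subset V$ be isotropic of dimension $d-u$, and let $G$ be a uniformly random Lagrangian. As $d\to\infty$, the law of $\dim(G\cap\Lambda)$ tends to the probability distribution $\cP_u$. The image of $G\cap\Lambda^\perp$ in $\Lambda^\perp/\Lambda$ is a uniformly random Lagrangian, independent of $\dim(G\cap\Lambda)$.
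\end{lemma}

\begin{proof}
For $e\ne0$, each Lagrangian of $e^\perp/e$ is the image of $2^d$ Lagrangians not containing $e$. By induction, a space of dimension $2(k+u)$ has $N_u2^{ku+k(k+1)/2}$ Lagrangians that meet a given isotropic subspace of dimension $k$ trivially. So, with $k=d-u-r$, the probability that $\dim(G\cap\Lambda)=r$ is
\[
\binom{d-u}{r}_{\!2}\,\frac{N_u}{N_d}\,2^{ku+k(k+1)/2},
\]
where the first factor is a Gaussian binomial coefficient. This tends to $\cP_u(r)$. No mass is lost in the limit, since the mean of $|G\cap\Lambda|$ is at most 2. The last assertion holds because the stabilizer of $\Lambda$ maps onto the symplectic group of $\Lambda^\perp/\Lambda$.
\end{proof}

\begin{lemma}\label{model}
Write $V=Y_0\oplus C$ with $Y_0$ and $C$ Lagrangian. Choose $c_1,\dots,c_\tau\in C$ and a symmetric $\tau\times\tau$ matrix $J$ over $\F_2$, uniformly and independently. Put
\[
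E=\{(y,e)\in Y_0\oplus\F_2^\tau:(Je)_i=\la y,c_i\ra\mbox{ for all }i\},\qquad
\varphi(y,e)=y+\sum_ie_ic_i.
\]
As $d$ and $\tau-d$ tend to infinity, $\varphi:E\to V$ is injective with probability $1-o(1)$, and the law of $\varphi(E)$ is within $o(1)$ in total variation of the uniform law on Lagrangians.
\end{lemma}

\begin{proof}
Since $J$ is symmetric, $\varphi(E)$ is isotropic. Since $\dim E\ge d$, it is Lagrangian whenever $\varphi$ is injective.

The stabilizer of $Y_0$ in the symplectic group is generated by ${\rm GL}(C)$ and the maps $y+c\mapsto y+\sigma(c)+c$, where $\sigma:C\to Y_0$ is symmetric. Applying one of these to $\varphi(E)$ amounts either to transforming the $c_i$ or to adding $\la\sigma(c_i),c_j\ra$ to $J_{ij}$. So the law of $\varphi(E)$ is invariant under this stabilizer. Its orbits on Lagrangians are classified by the dimension of the intersection with $Y_0$. By Lemma~\ref{lag}, it remains to prove injectivity and to show that the law of $\dim(\varphi(E)\cap Y_0)$ tends to $\cP_0$.

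The $c_i$ span $C$ with probability at least $1-2^{d-\tau}$. Fix such $c_i$, and let $I=\{e:\sum e_ic_i=0\}$. The kernel of $\varphi$ is $I\cap\ker J$, which is nonzero with probability at most $2^{\tau-d}2^{-\tau}=2^{-d}$. The space $\varphi^{-1}(Y_0)$ is isomorphic to the radical of $J|_I$, a uniformly random symmetric form of dimension $\tau-d$. The law of its corank tends to $\cP_0$, by MacWilliams's count of symmetric matrices of given rank~\cite{Mac}.
\end{proof}

\section{Quartic fields with a regular cubic resolvent}

Fix $\delta\in(0,1/4]$. For large $T$, put
\[
\ell=\log\log T,\qquad Q_1=\exp(\ell^2),\qquad Q_2=\exp(\ell^{50}),\qquad N_0=\exp((\log T)^{1/4}).
\]
We call $K$ {\it $T$-regular} if the following hold for all $z\in[Q_1,T]$.
\begin{itemize}
\item[(R1)] The numbers of odd primes $p\le z$ with $a(p)=0,1,3$ differ by at most $z^{1-\delta}$ from $\pi(z)/3$, $\pi(z)/2$, $\pi(z)/6$ respectively.
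\item[(R2)] Every nonzero $y\in H^1(\Q,M)$ with $n(y)\le T^2$ satisfies $\bigl|\sum_{p\le z,\,p\notin S}\lambda_y(p)\bigr|\le z^{1-\delta}$.
\end{itemize}

\begin{lemma}\label{cancel}
If $y$ satisfies the inequalities in {\rm(R2)}, then $A_y(N)\ll N/\log T$ for $N_0\le N\le T$.
\end{lemma}

\begin{proof}
By Rankin's trick, the $n$ with no prime factor above $Q_2$ contribute $\ll N^{1-1/\log Q_2}\ell^{O(1)}$. Write each other $n$ as $n'q$, where $q$ is its largest prime factor, and sum over $q$ first. These $n$ contribute
\[
\ll NQ_2^{-\delta}\sumf_{n'\le T}\frac{a(n')}{n'}\ll NQ_2^{-\delta}\log^3T.
\]
Both bounds suffice.
\end{proof}

Let $\cP(r,r')$ be the density of $(\rho,\rho^+)=(r,r')$ asserted in Theorem~\ref{main}. Say that $L_x$ has {\it type} $(r,r')$ if $(\rho,\rho^+)=(r,r')$, if $n(x)$ has a prime factor congruent to $3$ modulo $4$, and if every unit of $L_x$ is a rational multiple of a square. Let $B_{r,r'}(N)$ be the number of classes of this type among those counted by $B(N)$. The following is the main step of the proof.

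\begin{proposition}\label{key}
Fix $r$ and $r'$. As $T\to\infty$, we have
\[
B_{r,r'}(N)=\bigl(\cP(r,r')+o(1)\bigr)B(N)+O(|Y|N/\ell),
\]
uniformly for $N_0\le N\le T$ and for $(K,s)\in\cK$ with $K$ $T$-regular.
\end{proposition}

\begin{proof}
{\it Step 1: typical ramification.} Let $w$ be multiplicative with $0\le w(p)\le2$. The standard upper bound~\cite[Thm.~01]{HallT} gives
\begin{equation}\label{sieve}
\sumf_{n\le N}a(n)w(n)\ll\frac N{\log N}\exp\Bigl(\sum_{p\le N}\frac{a(p)w(p)}p\Bigr)
\ll N\ell^4\exp\Bigl(\sum_{p\le N}\frac{a(p)(w(p)-1)}p\Bigr).
\end{equation}
Here the primes lie outside $S$, and we used (R1) above $Q_1$ and $a(p)\le3$ below it. In particular, Lemmas~\ref{count} and~\ref{cancel} give $B(N)\ll N\ell^4+|Y|N/\log T$. The proposition is therefore trivial if $\dim Y>\sqrt\ell$. Assume from now on that $\dim Y\le\sqrt\ell$.

Let $n_0$ be the product of the prime factors of $n(x)$ up to $Q_2$, and let $t$ be the number of its other prime factors. Call $x$ {\it typical} if:
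\begin{itemize}
\item[(i)] $n_0$ has at most $\sqrt\ell$ prime factors;
\item[(ii)] at least $\log\ell$ of them split completely in $K$;
\item[(iii)] at least one of them is congruent to $3$ modulo $4$;
\item[(iv)] $\ell/10\le t\le10\ell$.
\end{itemize}
We use (\ref{sieve}) to bound the sum of $a(n)$ over the $n\le N$ that fail each condition, taking $w=1$ except where stated.

For (i), take $w=2$ up to $Q_2$; the bound is $N\ell^{O(1)}2^{-\sqrt\ell}$. For (ii), take $w=1/2$ at the split primes in $(Q_1,Q_2]$. These have $\sum a(p)/p=24\log\ell+O(1)$, so the bound is $O(N\ell^{-7})$. For (iii), take $w=0$ at the primes congruent to $3$ modulo $4$ in $(Q_1,Q_2]$. Only a third of all primes in this range have $a(p)=0$, so the chosen primes have $\sum a(p)/p\ge8\log\ell-O(1)$, and the bound is $O(N\ell^{-4})$. For (iv), note that $\sum_{Q_2<p\le N}a(p)/p$ lies in $[\ell/5,\ell]$, and take $w=1/2$ or $w=2$ above $Q_2$; the bound is $O(N\ell^4e^{-\ell/40})$. By Lemma~\ref{count}, all but $O(|Y|N/\ell)$ of the classes counted by $B(N)$ are typical.

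\medskip
{\it Step 2: symbols.} A nonzero $y\in Y$ cannot be locally trivial at all primes $p\le Q_2$ outside $S$. Otherwise $\lambda_y(p)=a(p)$ at these primes, contradicting (R1) and (R2). So we may fix a set $S_1$ of at most $\sqrt\ell$ primes up to $Q_2$ such that $Y\to V_{S_1}$ is injective.

For typical $x$, put $S_0=S\cup S_1\cup\{p:p\mid n_0\}$ and $\xi=x_{S_0}$. Divide the typical classes into {\it cells} according to $(n_0,\xi,t)$, and fix a cell. Write $V=V_{S_0}$ and $\dim V=2d$, so that $\log\ell\le d\ll\sqrt\ell$. By (PT) and the choice of $S_1$, the group $Y_0=Y(S_0)$ embeds in $V$ as a Lagrangian. Choose a Lagrangian complement $C$, and write $\xi=y_\xi+c_\xi$ with $y_\xi\in Y_0$ and $c_\xi\in C$.

A {\it marked prime} is a prime $q>Q_2$ together with a nonzero $m\in R_q$. It determines $c_m\in C$ by the rule $\la y,c_m\ra=\la y,m\ra$ for $y\in Y_0$. By (PT), there is a unique class $w_m\in H^1(\Q,M)$ that is unramified outside $S_0\cup\{q\}$ and has images $c_m$ in $V$ and $m$ in $R_q$.

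Consider the tuples $(m_1,\dots,m_t)$ of marked primes with $q_1<\dots<q_t$ and $q_1\cdots q_t\le N/n_0$. Write $c_i$ and $w_i$ for the associated elements, and put $b_{ij}=\la w_j,m_i\ra$ for $i\ne j$. Since $C$ is isotropic, reciprocity gives $b_{ij}=b_{ji}$. We call $((c_i),(b_{ij})_{i<j})$ the {\it symbol} of the tuple. The classes in the cell correspond bijectively to the tuples with $\sum c_i=c_\xi$, through
\[
x=y_\xi+w_1+\dots+w_t.
\]

We claim that the symbols are equidistributed. A nontrivial character of the group of symbols is given by a linear form $\sum_i\la y_i,c_i\ra+\sum_{i<j}k_{ij}b_{ij}$, with $y_i\in Y_0$ and $k_{ij}=k_{ji}\in\F_2$. Choose $j$ such that $y_j$ or some $k_{ij}$ is nonzero, and fix all $m_i$ with $i\ne j$. As a function of $m_j$, the linear form is a constant plus $\la y^*,m_j\ra$, where
\[
y^*=y_j+\sum_{i\ne j}k_{ij}w_i.
\]
This class is nonzero, since the $w_i$ are ramified at different primes outside $S_0$. Also $n(y^*)\le TQ_2^{\sqrt\ell}\le T^2$.

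The prime $q_j$ runs over an interval above $Q_2$ on which $y^*$ is unramified, and summing over its markings gives $\pm\lambda_{y^*}(q_j)$. By (R2), the sum over $m_j$ is $O\bigl(NQ_2^{-\delta}/(n_0\prod_{i\ne j}q_i)\bigr)$. The complete character sum is therefore $O(Nn_0^{-1}Q_2^{-\delta}\log^3T)$. By orthogonality, all symbols occur equally often up to an error of this size.

There are $\exp(O(\ell^2))$ symbols, and at most $10\ell\cdot4^d$ cells for each $n_0$. The sum of all errors over all cells is thus $\ll N\exp(O(\ell^2)-\delta\ell^{50})\ll N/\ell$. It now suffices to treat the symbol in each cell as uniformly random subject to $\sum c_i=c_\xi$.

\medskip
{\it Step 3: the Selmer groups.} Let $W$ be a subspace of $V$ with $\xi\in W\subset\xi^\perp$. Let $\Sel_W$ be the group of classes whose image in $V$ lies in $W$ and which lie in $\Lambda_p$ for all $p\notin S_0$. Modulo $x$, such a class has a unique representative
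\[
y'=y+\sum_{i=1}^te_iw_i,\qquad y\in Y_0,\quad e_t=0.
\]
By Lemma~\ref{local}, the condition at $q_i$ is $\la y'+e_ix,m_i\ra=0$. Explicitly, this is
\begin{equation}\label{redei}
\la y,c_i\ra+e_i\la y_\xi,c_i\ra+\sum_{j\ne i}(e_i+e_j)b_{ij}=0.
\end{equation}
The condition for $i=t$ follows from the others and from $W\subset\xi^\perp$, by reciprocity for $y'$ and $x$.

Put $\tau=t-1$, and define a symmetric $\tau\times\tau$ matrix by
\[
J_{ij}=b_{ij}\quad(i\ne j),\qquad J_{ii}=\la y_\xi,c_i\ra+\sum_{j\le t,\ j\ne i}b_{ij}.
\]
The entry $b_{it}$ occurs only in $J_{ii}$. Hence $J$ and $c_1,\dots,c_\tau$ are uniform and independent. The equations (\ref{redei}) with $i\le\tau$ define the space $E$ of Lemma~\ref{model}, so $\Sel_W/\F_2x\cong\varphi^{-1}(W)$. Both $d$ and $\tau-d$ tend to infinity with $T$, uniformly over the cells. Up to an error $o(1)$ in probability, we therefore have
\begin{equation}\label{GW}
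\Sel_W/\F_2x\cong G\cap W\quad\mbox{for all such }W,
\end{equation}
where $G$ is a uniformly random Lagrangian of $V$.

\medskip
{\it Step 4: conclusion.} The space $\Lambda=\bigoplus_{v\in S_0}\Lambda_v$ depends only on the cell. It is isotropic of dimension $d-u$ and contains $\xi$. Taking $W=\Lambda$ in (\ref{GW}), we see from Proposition~\ref{selmer} and Lemma~\ref{lag} that $\rho$ has limiting law $\cP_u$.

If $\Sigma$ is not totally real, then $\rho^+=\rho$. If it is, then $\xi_\infty=0$, and we also take $W=\Lambda\oplus V_\infty$. Thus $\rho^+-\rho$ is the dimension of the intersection of the nondegenerate plane $V_\infty$ with a uniformly random Lagrangian of the $2u$-dimensional space $\Lambda^\perp/\Lambda$. This Lagrangian is independent of $\rho$. The intersection has dimension at most 1, and is nonzero with probability $3/(2^u+1)$.

Finally, let $W$ be spanned by $\xi$ and by those elements of $\xi^\perp$ that lie in $\Lambda_p$ at all odd $p\in S_0$ and are local norms from $K_6$ at the completely split primes dividing $n_0$. This space also depends only on the cell. We have $\dim(V_2\oplus V_\infty)\le8$, so (ii) and Lemma~\ref{unit} give $\dim W\le d+5-\log\ell$. Hence $G\cap W=0$ with probability $1-o(1)$. The class attached to a unit in Lemma~\ref{unit} has its image in $\xi^\perp$ by reciprocity, so it lies in $\Sel_W$. When $\Sel_W=\F_2x$, every unit is therefore a rational multiple of a square.
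\end{proof}

\section{Proofs of Theorems~\ref{main}, \ref{units} and \ref{disc}}

We use three results from the literature.

First, Taniguchi and Thorne~\cite[Thm.~1.3]{TT} count cubic fields with local conditions, with an error term that is polynomial in the primes involved. The local mean of $a(p)$ is $(p^2+p)/(p^2+p+1)$. So there is a constant $\kappa>0$ such that, for squarefree $n$ prime to $S$,
\begin{equation}\label{TT}
\sum_{(K,s)\in\cK,\ D\le Z}a(n)=\kappa Z\prod_{p\mid n}\frac{p^2+p}{p^2+p+1}+O(n^3Z^{5/6}).
\end{equation}
The product is bounded above and below by positive constants.

Second, the number of $S_3$-cubic fields, or of $S_4$-quartic fields, of absolute discriminant at most $Z$ is asymptotic to a constant times $Z$. In the limit, their completions at any finite set of primes are independent. A prime $p$ ramifies with probability $O(1/p)$, and otherwise its Frobenius class is that of a uniformly random permutation~\cite[Thm.~1.3]{Bsieve}.

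Third, there is an absolute constant $c$ with the following property~\cite{HT}. The cuspidal automorphic $L$-functions over $\Q$ of degree at most 3 and analytic conductor at most $Z$ have altogether
\begin{equation}\label{zero}
O_\varepsilon(Z^{c(1-\sigma)+\varepsilon})
\end{equation}
zeros with real part at least $\sigma$ and imaginary part at most $Z$ in absolute value. This applies to quadratic Dirichlet $L$-functions, to $\zeta_K/\zeta$, and to $\zeta_{L_y}/\zeta$ for $y\ne0$. Indeed, the last of these comes from an irreducible representation induced from a character of $K$, and so is cuspidal on ${\rm GL}_3$ by~\cite{JPSS}.

\begin{lemma}\label{regular}
For every $\varepsilon>0$ there is a $\delta>0$ such that the fields $K$ with $D\le T$ that are not $T$-regular have only $O(T^\varepsilon)$ different quadratic resolvents.
\end{lemma}

\begin{proof}
Conditions (R1) and (R2) concern $L$-functions of the three kinds above, of conductor $O(T^5)$. Each of them determines the quadratic resolvent of $K$. For small $\delta$, (\ref{zero}) shows that all but $O(T^\varepsilon)$ of them have no zero with real part at least $1-3\delta$ and height at most $T$. For such an $L$-function and $z\le T$, the explicit formula bounds the sum of the coefficients at primes up to $z$ by $O(z^{1-3\delta}\log^2T)$. The ramified primes contribute $O(\log T)$. For $z\ge Q_1$ both terms are $o(z^{1-\delta})$.
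\end{proof}

\begin{lemma}\label{small}
For $0<\theta\le1/100$ we have
\[
\sum_{(K,s)\in\cK,\ D\le X^\theta}B(X/D)\ll X+\theta X\log X,
\]
with an implied constant independent of $\theta$.
\end{lemma}

\begin{proof}
For $y\in Y$, consider the Dirichlet series with coefficients $\lambda_y(n)$ on squarefree $n$ prime to $S$. It equals $\zeta_K$ (if $y=0$) or $\zeta_{L_y}/\zeta$ (if $y\ne0$), times an Euler product that is holomorphic and $O_\varepsilon(D^\varepsilon)$ in real part at least $3/4$. Let $c_K$ be its residue at 1 when $y=0$. Mellin inversion and the convexity bound give
\begin{equation}\label{smooth}
\sumf_n\lambda_y(n)e^{-n/N}={\bf1}_{y=0}\,c_KN+O(D^{1/2}N^{3/4}).
\end{equation}
Majorizing the condition $n(x)\le N$ by $e^{1-n(x)/N}$ and using Lemma~\ref{count} and (\ref{Y}), we get $B(N)\ll c_KN+DN^{3/4}$. By partial summation, it suffices to prove that $\sum_{D\le Z}c_K\ll Z$.

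By (\ref{zero}), there is a small absolute constant $\delta_1>0$ such that, for all but $O(Z^{1/2})$ of the fields with $D\le Z$, the function $\zeta_K/\zeta$ has no zero with real part at least $1-3\delta_1$ and height at most $Z$. The Borel--Carath\'eodory and three circles theorems then bound it by $Z^{o(1)}$ in real part at least $1-\delta_1$, up to height $Z/2$. For these fields and $y=0$, the error in (\ref{smooth}) may thus be replaced by $O(N^{1-\delta_1}Z^{o(1)})$. Take $N=Z^{1/30}$ and sum over $K$ using (\ref{TT}). This shows that these fields contribute $O(Z)$. Each remaining field has $c_K\ll_\varepsilon Z^\varepsilon$.
\end{proof}

The numbers $\cP(r,r')$ sum to 1. For all three theorems, it is therefore enough to show that the fields of each type $(r,r')$ have limiting proportion $\cP(r,r')$.

\vspace{2ex}
\noindent{\bf Proof of Theorems~\ref{main} and~\ref{units}:}
Put $T=X$ and $N_K=X/(f_SD)$. The number of $L\in\Sigma$ with $H(L)\le X$ is $\sum B(N_K)+O(X)$. Here the sum is over $(K,s)\in\cK$ with $N_K\ge1$, and the error accounts for the classes $x=0$. Fix $\theta\le1/100$, and take $\delta$ from Lemma~\ref{regular} with $\varepsilon=\theta/10$. We discard three sets of pairs.

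The pairs with $N_K<N_0$ contribute $O(X\log^3N_0)=O(X(\log X)^{3/4})$, by Lemma~\ref{count} and (\ref{Y}).

The pairs with $D\le X^\theta$ contribute $O(X+\theta X\log X)$, by Lemma~\ref{small}.

Now consider the pairs with $D>X^\theta$ for which $K$ is not $T$-regular. Fix a quadratic discriminant $\Delta$. By class field theory and the trivial bound for the class number, there are $O_\varepsilon(|\Delta|^{1/2+\varepsilon}k^\varepsilon)$ cubic fields of discriminant $\Delta k^2$. So $O(Z^{0.51})$ cubic fields with $D\le Z$ have a given quadratic resolvent. Using Lemma~\ref{count} and (\ref{Y}), and summing dyadically, we find that these pairs contribute
\[
\ll X^{1+\theta/10}\,X^{\theta(0.51+0.28-1)}\log^2X=o(X).
\]

Let $\cK'$ be the set of remaining pairs. Since $\sum|Y|N_K\ll X\log X$ by (\ref{Y}), Proposition~\ref{key} gives
\[
\sum_{\cK'}B_{r,r'}(N_K)=\bigl(\cP(r,r')+o(1)\bigr)\sum_{\cK'}B(N_K)+o(X\log X).
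\]
By Lemmas~\ref{count} and~\ref{cancel},
\[
\sum_{\cK'}B(N_K)\ge|V_S|^{-1/2}\sum_{\cK'}A_0\bigl(\min(N_K,X^{1/30})\bigr)-O(X).
\]
The last sum, if extended over all of $\cK$, is $\gg X\log X$ by (\ref{TT}). The discarded pairs contribute $o(X\log X)$ to it: the bounds above apply to the first and third sets, and the second contributes $O(X^{\theta+1/30}\log^2X)$. Thus $\sum_{\cK'}B(N_K)\gg X\log X$ for large $X$, with a constant independent of $\theta$.

The proportion of fields of type $(r,r')$ is therefore $\cP(r,r')+O(\theta)+o(1)$. Let $X\to\infty$ and then $\theta\to0$. $\Box$

\vspace{2ex}
\noindent{\bf Proof of Theorem~\ref{disc}:}
Let $N$ be large, and take $T=N^2$ and $\delta=1/4$. Throughout, $X$ is sufficiently large in terms of $N$, and $o(\cdot)$ refers to $N\to\infty$. We count the $L\in\Sigma_N$ with $Df(L)^2\le X$. By Lemma~\ref{count} and (\ref{Y}), the number with $f(L)>N^2$ is
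\[
\ll\sum_{D\le X/N^4}|Y|(X/D)^{1/2}\log^2(X/D)\ll XN^{-2}\log^2N=o(X/N).
\]
Put $Z=X/N^2$, $N'=N/f_S$ and $N_K=\min(N^2,(X/D)^{1/2})/f_S$. The number of remaining fields is
\begin{equation}\label{diff}
\sum_{(K,s)\in\cK,\ D\le Z}\bigl(B(N_K)-B(N')\bigr).
\end{equation}
Here $N_0\le N'\le N_K\le T$, and $\sum|Y|N_K\ll X/N$ by (\ref{Y}).

Each nonzero $y$ that occurs in (R2) for some $K$ with $D\le Z$ gives a different quartic field $L_y$, of absolute discriminant $O(ZT^4)$. The number $\lambda_y(p)$ is determined by $L_y\otimes\Q_p$. As $Z\to\infty$, these numbers for $p\le T$ become independent bounded random variables on the set of all $S_4$-quartic fields in that range, with means $O(1/p)$. By Hoeffding's inequality, the number of pairs $(K,y)$ violating (R2) is
\[
\ll ZT^5\exp(-c_1Q_1^{1/2})\ll ZT^{-2}
\]
for an absolute constant $c_1>0$. The same argument for cubic fields gives this bound for the number of $K$ violating (R1).

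Each $A_y(N_K)$ or $A_y(N')$ is $O(T\log^2T)$. Together with Lemmas~\ref{count} and~\ref{cancel}, this shows two things. The fields $K$ that are not $T$-regular contribute $o(X/N)$ to $\sum B(N_K)$. Also, in the sums of $B(N_K)$ and $B(N')$ over all pairs, we may replace $B$ by $|V_S|^{-1/2}A_0$ at a cost of $o(X/N)$. Hence (\ref{TT}) gives
\[
\sum B(N_K)\ll\frac XN+\sum_{n\ge1}\frac X{\max(N,n)^2}\ll\frac XN.
\]
Keeping only the terms with $D\le Z/4$ and $N'<n\le2N'$, it also shows that (\ref{diff}) is $\gg X/N$. Thus $\Sigma_N$ has positive lower density for large $N$, and so for all $N$.

Now apply Proposition~\ref{key} at $N_K$ and at $N'$. The number of fields of type $(r,r')$ is $\cP(r,r')$ times (\ref{diff}), up to an error $o(X/N)$. This proves the theorem. $\Box$

\section{Proofs of Corollaries}

We take $\Sigma$ with $L_2$ unramified, so that $u=2$ in the totally real case and $u=1$ otherwise.

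\vspace{2ex}
\noindent{\bf Proof of Corollary~\ref{c1}:}
The relevant densities in Theorem~\ref{main} are positive. By Theorem~\ref{disc}, each property has positive lower density in $\Sigma_N$ for large $N$, and $\Sigma_N$ has positive lower density among all quartic fields. $\Box$

\vspace{2ex}
\noindent{\bf Proof of Corollary~\ref{c2}:}
A unit in $\Q^\times L^{\times2}$ is totally positive or totally negative. If all units have this form, then changing signs makes a system of fundamental units totally positive. Now apply Theorem~\ref{disc} to the property in Theorem~\ref{units}. $\Box$

\vspace{2ex}
\noindent{\bf Proof of Corollary~\ref{c3}:}
These fields form a finite union of families with $u=2$. We showed in Section~6 that $100\%$ of the fields in each family have a type, and these satisfy $g^+=g+1$ by Proposition~\ref{selmer}. For them, $\dim\Cl_2^+-\dim\Cl_2=1+\rho^+-\rho$. Summing Theorem~\ref{main}(c) over $r$ gives the result. $\Box$

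\end{document}
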